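\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremi}{Theorem}
\renewcommand{\thetheoremi}{\Alph{theoremi}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\act}{\curvearrowright}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\sA}{{\mathscr A}}
\newcommand{\sB}{{\mathscr B}}
\newcommand{\sC}{{\mathscr C}}
\newcommand{\sF}{{\mathscr F}}
\newcommand{\sG}{{\mathscr G}}
\newcommand{\sP}{{\mathscr P}}
\newcommand{\sQ}{{\mathscr Q}}
\newcommand{\ft}{{\mathfrak t}}
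\newcommand{\Pb}{{\mathbb P}}
\newcommand{\Eb}{{\mathbb E}}
\newcommand{\m}{{\rm m}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title{Entropy, lattices in products, and orbit equivalence rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Lambda$ be a lattice in a product $G\times\Gamma$ of locally compact second countable groups, with $G$ nonamenable and $\Gamma$ noncompact. We prove that a free p.m.p.\ action of $\Lambda$ has the same maximum sofic entropy as every free action of a countable group that is orbit equivalent to it. We then prove that, when the action is ergodic, every cocycle into a countable group is cohomologous modulo a finite subgroup to a cocycle of the outer Pinsker factor. In the absence of finite normal subgroups, completely positive entropy therefore implies orbit equivalence superrigidity. Both results rest on a version of Kerr and Li's property SC in which edges carry arbitrary measurable weights.
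\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An orbit equivalence remembers only how a space is divided into orbits, and for many groups this is too little to recover entropy. All free ergodic p.m.p.\ actions of countably infinite amenable groups are orbit equivalent \cite{OW80}, and so are all nontrivial Bernoulli actions of the free group on two generators \cite{Bow11}. To restore the invariant one can restrict either the cocycles or the group.

Along the first line, Austin proved that integrable orbit equivalence preserves entropy for finitely generated amenable groups \cite{Aus16a}. Kerr and Li extracted from his proof a sparse connectivity condition, property SC. They used it to compare sofic entropies under Shannon orbit equivalence when one group has a w-normal amenable subgroup that is neither locally finite nor virtually cyclic \cite{KL21}. In \cite{KL23} they turned to products $G\times\Gamma$ of countably infinite sofic groups, not both locally finite. They showed that if a free action $G\times\Gamma\act(X,\mu)$ is \emph{boundedly} orbit equivalent to a free \emph{uniquely ergodic} action $H\act(Y,\nu)$, then
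\begin{equation}\label{E-KL}
h_\nu(H\act Y)\ge\underline h_\mu(G\times\Gamma\act X),
\end{equation}
where $h$ is the maximum and $\underline h$ the infimum of the sofic entropies over all sofic approximation sequences.

Along the second line, Popa proved that Bernoulli actions of nonamenable products of infinite groups are cocycle superrigid \cite{Pop08}, and Bowen and Tucker-Drob extended this to lattices in products \cite{BT22}. They conjectured that for every Bernoulli cocycle superrigid group the entropy of all free ergodic actions is an orbit equivalence invariant. They proved this for their weak Pinsker entropy and left it open for sofic and Rokhlin entropy.

We settle the conjecture for lattices in products. Say that a countable group is of \emph{product type} if it has a wq-normal subgroup (Section~\ref{SS-def}) which is a lattice in a product $G\times\Gamma$ of locally compact second countable groups with $G$ nonamenable and $\Gamma$ noncompact. The lattice need not be cocompact or finitely generated. Besides all nonamenable products of two infinite groups, this class contains irreducible lattices such as ${\rm SL}_2(\mathbb Z[1/p])$ and the simple groups of Burger and Mozes.

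\begin{theoremi}\label{T-A}
Let $\Lambda$ be a group of product type and $H$ a countable group. Let $\Lambda\act(X,\mu)$ and $H\act(Y,\nu)$ be orbit equivalent free p.m.p.\ actions. Then
\[
h_\nu(H\act Y)=h_\mu(\Lambda\act X).
\]
If the actions are ergodic then they also have the same Rokhlin entropy.
\end{theoremi}

For nonamenable products this removes boundedness and unique ergodicity from \eqref{E-KL}, replaces the infimum by the maximum, and gives equality. The amenable products in \eqref{E-KL} are covered by \cite[Theorem~A]{KL21}. The two examples in the first paragraph show that neither the nonamenability of $G$ nor the noncompactness of $\Gamma$ can be dropped.

Much more than a number is preserved. Write $\Pi$ for the outer Rokhlin Pinsker algebra, which consists of the sets lying in factors of arbitrarily small entropy (Section~\ref{SS-Rokhlin}). The action has \emph{completely positive entropy} if $\Pi$ is trivial. Our second theorem shows that cocycles are essentially carried by $\Pi$.

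\begin{theoremi}\label{T-B}
Let $\Lambda\act(X,\mu)$ be a free ergodic p.m.p.\ action of a group of product type, and let $c:\Lambda\times X\to H$ be a cocycle into a countable group. Then there is a finite subgroup $K$ of $H$ such that $c$ is cohomologous to a cocycle with values in the normalizer $N_H(K)$ whose image in $N_H(K)/K$ is $\Pi$-measurable.
\end{theoremi}

In particular, an action with completely positive entropy is cocycle superrigid for all torsion-free countable targets. Unlike in \cite{Pop08}, no malleability is assumed. When $\Lambda$ is sofic, every free factor of a Bernoulli action has completely positive entropy \cite{Ker14,AS21}. Popa's quotients $K^\Lambda/K$ \cite{Pop06} then show that the finite subgroup cannot be omitted: the cocycle defining the extension $K^\Lambda\to K^\Lambda/K$ is not cohomologous to a homomorphism, because $K^\Lambda$ has no finite factor. For orbit equivalences we obtain the following.

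\begin{theoremi}\label{T-C}
In Theorem~\ref{T-A}, suppose that the actions are ergodic and that $H$ has no nontrivial finite normal subgroup. Then the orbit equivalence cocycle $\Lambda\times X\to H$ is cohomologous to a $\Pi$-measurable cocycle. If in addition $\Lambda$ has no nontrivial finite normal subgroup and its action has completely positive entropy, then the actions are conjugate via an isomorphism $\Lambda\to H$.
\end{theoremi}

There is also a topological consequence, which for nonamenable products sharpens Theorems~C and~D of \cite{KL23}.

\begin{theoremi}\label{T-D}
Let $\Lambda$ be a group of product type and $H$ a countable group. Topologically free actions of $\Lambda$ and $H$ on compact metrizable spaces which are continuously orbit equivalent have the same maximum sofic topological entropy.
\end{theoremi}

Our strategy is to strengthen property SC so that the price of an edge is an arbitrary measurable function of the edge. The resulting property WSC depends only on the orbit relation, and it allows one to record any cocycle on a complete section using little entropy. The main difficulty is that these prices need not be integrable. We overcome it by transporting edges in the $\Gamma$-direction along the $G$-direction. By nonamenability the transported copies spread exponentially, so that a long edge can be replaced by a detour of logarithmic price. Theorem~\ref{T-B} needs a further idea, since a cocycle that descends to each of a decreasing sequence of factors need not descend to their intersection. We control the transfer functions by combining reverse martingale convergence with a relative spectral gap.

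Several ingredients are borrowed. The merging of classes that touch infinitely often goes back to Gaboriau \cite{Gab00}. The diamond-shaped sets and the count of neighbouring cells in Section~\ref{SS-sparse} come from the proofs of fixed price one for products by Khezeli \cite{Khe25} and Slutsky \cite{Slu26}. The passage between sofic approximations in Section~\ref{S-entropy} is modelled on \cite{KL21,KL23}. Lemma~\ref{L-gap} is a relative form of theorems of Hayes \cite{Hay18} and Seward \cite{Sew23}, and we include a proof. We do not settle the conjecture of Bowen and Tucker-Drob in full; in particular we prove nothing for general groups with property (T).

Section~\ref{S-prelim} fixes notation. In Section~\ref{S-WSC} we show that free actions of groups of product type have property WSC (Theorem~\ref{T-WSC}). Combined with Theorem~\ref{T-entropy} this gives Theorems~\ref{T-A} and~\ref{T-D}, and combined with Theorem~\ref{T-descent} it gives Theorems~\ref{T-B} and~\ref{T-C}.

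\section{Preliminaries}\label{S-prelim}

\subsection{Basic notation and terminology}

Throughout, $\Lambda$ is a countably infinite group and $\Lambda\act(X,\mu)$ is a free p.m.p.\ action on a standard probability space. Sets and maps are Borel, $\sigma$-algebras are taken modulo null sets, and invariant null sets are discarded without comment. Choices of points or finite paths in an orbit are made Borel by enumerating $\Lambda$. A \emph{complete section} is a set that meets every orbit.

Write $\Ent(\xi)$ for the Shannon entropy of a countable partition and $\ent(p)$ for that of the vector $(p,1-p)$. Since $\ent(p)\le p\log(e/p)\le ap+e^{-a}$ for every $a$, we have for all $n\ge1$
\begin{equation}\label{E-ent}
\sum_{j\ge1}\ent(p_j)\le(n+1)\sum_{j\ge1}jp_j+e^{-n}.
\end{equation}
So the left side is small whenever $\sum_jjp_j$ is small.

\subsection{Orbit relations and random samples}\label{SS-orbit}

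The orbit relation $\cR$ carries the measure $\bar\mu(E)=\int|\{y:(x,y)\in E\}|\,d\mu(x)$. The \emph{type} of a pair $(x,\lambda x)$ is $\lambda$. The measure $\bar\mu$ is invariant under $\Lambda\times\Lambda$, so the mass transport principle applies to transports among the points and pairs of an orbit. We refer to \cite{KM04} for this and for the marker lemma.

A Borel graph of bounded degree has a finite Borel colouring and a Borel maximal independent set \cite{KST99}. Hence for each finite $E\subseteq\Lambda$ there is a map $\chi$ from $X$ to a finite set which is injective on every $Ex$. Retaining each colour class independently with probability $\pi$ produces a random set $W\subseteq X$ such that, for each $x$, the events $\lambda x\in W$ for $\lambda\in E$ are independent and have probability $\pi$. We call $W$ a \emph{$\pi$-sample}, with $E$ understood to be large enough for the computation at hand. This device is in the spirit of \cite{AW13}.

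\subsection{Sofic measure entropy}

Write $\m$ for the uniform probability measure on a finite set $V$. A \emph{model} is a pair of maps $\sigma:\Lambda\to\Sym(V)$ and $\varphi:V\to X$. A \emph{test} $\ft=(\sC,F,\delta)$ consists of a finite partition of $X$, a finite set $e\in F\subseteq\Lambda$, and a $\delta>0$. The model \emph{passes} $\ft$ if
\begin{enumerate}
\item for $\lambda,\lambda'\in F$, each of the conditions $\sigma_\lambda\sigma_{\lambda'}v=\sigma_{\lambda\lambda'}v$ and (when $\lambda\ne\lambda'$) $\sigma_\lambda v\ne\sigma_{\lambda'}v$ fails on a set of measure at most $\delta$,
\item $\sum_{A\in\sC_F}|\m(\varphi^{-1}A)-\mu(A)|<\delta$, where $\sC_F=\bigvee_{\lambda\in F}\lambda\sC$,
\item $\sum_{A\in\sC}\m(\sigma_\lambda\varphi^{-1}A\,\Delta\,\varphi^{-1}\lambda A)<\delta$ for $\lambda\in F$.
\end{enumerate}
Tests are directed by refining $\sC$, enlarging $F$, and decreasing $\delta$. For a finite partition $\sP$, the \emph{$\sP$-name} of $\varphi$ is the map sending $v$ to the atom containing $\varphi v$. Let $N(\sP,\ft,\sigma)$ be the number of $\sP$-names of maps $\varphi$ such that $(\sigma,\varphi)$ passes $\ft$. A sequence $\Sigma=\{\sigma_k:\Lambda\to\Sym(V_k)\}$ is a sofic approximation sequence if it eventually satisfies (i) for every $F$ and $\delta$, and then
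\[
h_{\Sigma,\mu}(\Lambda\act X)=\sup_\sP\inf_\ft\limsup_{k\to\infty}\frac1{|V_k|}\log N(\sP,\ft,\sigma_k).
\]
This agrees with the definition in \cite{KL23}, because every homomorphism from a finite algebra of sets to the power set of $V$ is induced by a map $V\to X$. The maximum over $\Sigma$ is $h_\mu(\Lambda\act X)$, which is $-\infty$ if $\Lambda$ is not sofic.

\subsection{Rokhlin entropy and Pinsker algebras}\label{SS-Rokhlin}

Write $\sB(\xi)$ and $\sB_\Lambda(\xi)$ for the $\sigma$-algebra and the invariant $\sigma$-algebra generated by a partition or function $\xi$. The \emph{Rokhlin entropy} of an ergodic action is the infimum of $\Ent(\xi)$ over countable generating partitions. We use one published fact about it, a case of Seward's subadditivity theorem \cite{Sew19}: if $\xi\vee\zeta$ is generating, then the Rokhlin entropy is at most $\Ent(\zeta)+\Ent(\xi\mid\sB_\Lambda(\zeta))$.

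For an invariant $\sigma$-algebra $\sF$, let $\Pi(\sF)$ consist of the sets $A$ such that for every $\eps>0$ there is a $\xi$ with $\Ent(\xi)<\eps$ and $A\in\sF\vee\sB_\Lambda(\xi)$. Joining partitions with summable entropies shows that $\Pi(\sF)$ is an invariant $\sigma$-algebra and, by separability, that for each $\eps$ a single $\xi$ serves for all $A\in\Pi(\sF)$. Hence $\Pi(\Pi(\sF))=\Pi(\sF)$. When $\sF$ is trivial we get the \emph{outer Pinsker algebra} $\Pi$.

\section{Property WSC}\label{S-WSC}

\subsection{Definition and permanence}\label{SS-def}

A \emph{graph} is a set $\Phi\subseteq\cR$, and $\langle\Phi\rangle$ is the equivalence relation on $X$ that it generates. A \emph{weight} is a symmetric function $w:\cR\to[1,\infty)$, and $w(\Phi)=\int_\Phi w\,d\bar\mu$.

\begin{definition}
The action has \emph{property WSC} (weighted sparse connectivity) if for every weight $w$ and $\eps>0$ there are a complete section $W$ and a graph $\Phi$ such that $w(\Phi)<\eps$ and $\cR|_W\subseteq\langle\Phi\rangle$.
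\end{definition}

This is plainly an orbit equivalence invariant. The goal of this section is the following.

\begin{theorem}\label{T-WSC}
Every free p.m.p.\ action of a group of product type has property WSC.
\end{theorem}

An \emph{orbit map} is a map $\rho:X\to X$ with $\rho x\in\Lambda x$ for all $x$. Put $\rho\Phi=\{(\rho x,\rho y):(x,y)\in\Phi\}$. By mass transport, $\bar\mu(\rho\Phi)\le\bar\mu(\Phi)$ and $w(\rho\Phi)\le\int_\Phi w(\rho x,\rho y)\,d\bar\mu$. For a subequivalence relation $\cS\subseteq\cR$ set
\[
\cost_w(\cS)=\inf\{w(\Phi):\rho\cS\subseteq\langle\Phi\rangle\text{ for some orbit map }\rho\}.
\]
Property WSC says exactly that $\cost_w(\cR)=0$ for all $w$.

Call $\cS'\supseteq\cS$ a \emph{cheap extension} of $\cS$ if for every weight $w$ and $\eps>0$ there is a graph $\Phi$ with $w(\Phi)<\eps$ and $\cS'\subseteq\langle\cS\cup\Phi\rangle$. This notion is transitive and is preserved by countable increasing unions. Applying it to the weights $w(\rho x,\rho y)$ shows that $\cost_w(\cS')=\cost_w(\cS)$.

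Pairs $(x,y)$ and $(x',y')$ are \emph{$\cS$-parallel} if $(x,x')\in\cS$ and $(y,y')\in\cS$. Let $\cS^+$ be generated by $\cS$ and all pairs which are $\cS$-parallel to infinitely many pairs of one type.

\begin{lemma}\label{L-touch}
\begin{enumerate}
\item Suppose that $\bar\mu(E)<\infty$ and each element of $E$ is $\cS$-parallel to at least $N$ elements of $E$, where $N\le\infty$. Then for every $\eps>0$ there is an $E'\subseteq E$ with $\bar\mu(E')\le\bar\mu(E)/N+\eps$ and $E\subseteq\langle\cS\cup E'\rangle$.
\item $\cS^+$ is a cheap extension of $\cS$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parallelism is a measure-preserving countable equivalence relation on $E$. For (i), choose one element from each finite class and apply the marker lemma to the infinite classes.

For (ii), let $E_{\lambda,k}$ be the set of pairs of type $\lambda$ and weight at most $k$ which are parallel to infinitely many such pairs. By recurrence, every infinite parallelism class of pairs of type $\lambda$ meets some $E_{\lambda,k}$. Apply (i) with $N=\infty$ to each $E_{\lambda,k}$, with errors so small that the total weight is less than $\eps$.
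\end{proof}

An infinite subgroup $\Lambda_0$ is \emph{wq-normal} in $\Lambda$ if there is an increasing chain of subgroups $\Lambda_\beta$ from $\Lambda_0$ to $\Lambda$, indexed by a countable ordinal and continuous at limits, such that $\Lambda_{\beta+1}$ is generated by elements $\lambda$ for which $\Lambda_\beta\cap\lambda^{-1}\Lambda_\beta\lambda$ is infinite. Infinite w-normal subgroups are wq-normal.

\begin{proposition}\label{P-normal}
If $\Lambda_0$ is wq-normal in $\Lambda$ and $\Lambda_0\act X$ has property WSC, then so does $\Lambda\act X$.
\end{proposition}

\begin{proof}
Let $\cR_\beta$ be the orbit relation of $\Lambda_\beta$. For $\gamma\in\Lambda_\beta\cap\lambda^{-1}\Lambda_\beta\lambda$ the pairs $(x,\lambda x)$ and $(\gamma x,\lambda\gamma x)$ are $\cR_\beta$-parallel, so $\cR_{\beta+1}\subseteq\cR_\beta^+$. By transfinite induction $\cR$ is a cheap extension of $\cR_0$.
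\end{proof}

Given a weight $w$ and a graph $\Psi$, define $d_\Psi(x,y)$ to be the infimum, over finite paths from $x$ to $y$ in their orbit, of the total weight of the steps not belonging to $\langle\Psi\rangle$. This is a pseudometric on each orbit. It is at most $w$, and it decreases as $\Psi$ grows.

\begin{lemma}\label{L-route}
If $r\ge1$ and $d_\Psi\le r$ on $E\subseteq\cR$, then there is a graph $\Phi\supseteq\Psi$ with $E\subseteq\langle\Phi\rangle$ and $w(\Phi)\le w(\Psi)+2r\bar\mu(E)$.
\end{lemma}

\begin{proof}
For each pair in $E$ choose a path whose steps outside $\langle\Psi\rangle$ weigh at most $2r$, and add those steps to $\Psi$. The bound follows by mass transport.
\end{proof}

\subsection{Parallel transport}\label{SS-transport}

For the rest of Section~\ref{S-WSC}, $\Lambda$ is a lattice in $L=G\times\Gamma$ with $G$ nonamenable and $\Gamma$ noncompact. These groups are unimodular. We write $\vol$ for their Haar measures, normalized so that the measure on $L$ is the product measure and a fixed set $D$ with $L=\bigsqcup_\lambda D\lambda$ has volume one.

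The induced action of $L$ on $Z=D\times X$ is given by
\[
\ell(d,x)=(d',\lambda x),\qquad\text{where }\ell d=d'\lambda.
\]
It is free and preserves $\vol\times\mu$. Let $p:Z\to X$ be the projection. Each $L$-orbit has the form $D\times\Lambda x$ and carries Haar measure, for which the fibres of $p$ have volume one. If $L=\Lambda$, one can simply take $Z=X$.

By nonamenability there is a compactly supported symmetric probability measure $\alpha$ on $G$ whose convolution operator on $L^2(G)$, and hence on $L^2(L)$, has norm at most $1/8$. (Take a power of a measure of norm less than one; see \cite[Appendix~G]{BHV08}.) From now on $z$ is a random point of $Z$ with law $\vol\times\mu$, and $s$ is an independent element of $G$ with law $\alpha$. All other random group elements are independent of $(z,s)$. If $\ell$ is any of these random elements, then $\ell z$ has the same law as $z$ and is independent of $\ell$.

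\begin{lemma}\label{L-core}
Let $t$ be a random element of $\Gamma$ and let $\delta>0$. Let $E\subseteq\cR$ be symmetric and $P\subseteq\Lambda$ finite, with
\[
\Pb((pz,psz)\notin E)\le\delta,\qquad\Pb(ptz\notin Ppz)\le2\delta.
\]
Call $(x,y)$ and $(x',y')$ adjacent if $(x,x'),(y,y')\in E$. Then there are a set $\cC$ of pairs with types in $P$ and a function $m:\cR\to[0,1]$ of integral one such that
\begin{enumerate}
\item $\Pb((pz,ptz)\notin\cC)\le32\delta$,
\item in the adjacency graph on $\cC$, the sum of $m$ over any ball of radius $j$ is at least $4^j\delta/|P|$.
\end{enumerate}
\end{lemma}

\begin{proof}
For pairs $b,b'$ in one orbit put
\begin{align*}
m(b)&=\Eb\vol\{u:(pu,ptu)=b\},\\
m(b,b')&=\Eb\vol\{u:(pu,ptu)=b,\ (psu,ptsu)=b'\},
\end{align*}
where $u$ ranges over the corresponding $L$-orbit. Extend both additively to sets of pairs. Then $m(b)\le1$, $m(b,b')=m(b',b)$, and $\sum_{b'}m(b,b')=m(b)$. The random pair $a=(pz,ptz)$ has density $m$ with respect to $\bar\mu$. The pair $a'=(psz,ptsz)$ has conditional law $m(a,\cdot)/m(a)$, and $(a,a')$ is exchangeable. The norm bound for $\alpha$, applied for each value of $t$, and the Cauchy--Schwarz inequality give
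\begin{equation}\label{E-mix}
m(U,U')\le\tfrac18\sqrt{m(U)m(U')}.
\end{equation}

Let $\cC_0$ be the set of pairs $b$ with type in $P$ and $m(b)\ge\delta/|P|$, so that $\Pb(a\notin\cC_0)\le3\delta$. Call $(b,b')$ \emph{open} if $b$ and $b'$ are adjacent elements of $\cC_0$. Since $s$ and $t$ commute, $(ptz,ptsz)$ has the same law as $(pz,psz)$. Hence $(a,a')$ fails to be open with probability at most $8\delta$.

Let $\cC_{n+1}$ consist of those $b\in\cC_n$ for which the sum of $m(b,b')$ over the $b'\in\cC_n$ adjacent to $b$ is at least $m(b)/4$. Put $\cC=\bigcap_n\cC_n$, and for $b\notin\cC$ let $n(b)$ be the least $n$ with $b\notin\cC_n$. Given $a\notin\cC$, with probability at least $3/4$ either $(a,a')$ is not open, or $a'\notin\cC$ and $n(a')<n(a)$. By exchangeability the event that $a,a'\notin\cC$ and $n(a')<n(a)$ has probability at most $\Pb(a\notin\cC)/2$. Thus
\[
\tfrac34\Pb(a\notin\cC)\le8\delta+\tfrac12\Pb(a\notin\cC),
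\]
which is (i).

By dominated convergence, each $b\in\cC$ sends mass at least $m(b)/4$ to its neighbours in $\cC$. So if $U'$ is the set of neighbours in $\cC$ of a finite set $U\subseteq\cC$, then $m(U)/4\le m(U,U')$, and \eqref{E-mix} gives $m(U')\ge4m(U)$. This passes to infinite $U$ by exhaustion, and (ii) follows by induction.
\end{proof}

The next lemma is what tames an arbitrary weight. The constant in it is independent of $t$.

\begin{lemma}\label{L-tame}
For every weight $w$ and $\delta\in(0,1)$ there is a constant $C$ with the following property. Let $t$ be a random element of $\Gamma$, let $P\subseteq\Lambda$ be a nonempty finite set with $\Pb(ptz\notin Ppz)\le2\delta$, and let $0<\eps\le1/2$. Then there is a graph $\Psi$ with $w(\Psi)\le\eps$ and
\[
\Pb\big(d_\Psi(pz,ptz)>C\log(|P|/\eps)\big)\le32\delta.
\]
\end{lemma}

\begin{proof}
Fix a symmetric set $E$ of pairs, with finitely many types and weights at most some $w_0$, such that $\Pb((pz,psz)\notin E)\le\delta$. Take $\cC$ and $m$ from Lemma~\ref{L-core}. The adjacency graph on $\cC$ has bounded degree, so we can choose maximal sets $N_j\subseteq\cC$ whose elements are at mutual distance more than $2j$. The $j$-balls around these elements are disjoint, so mass transport gives $\bar\mu(N_j)\le4^{-j}|P|/\delta$.

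For each $j\ge j_0$, join every element of $N_j$ to an element of $N_{j+1}$ by a path in $\cC$ of length at most $2j+2$. The two coordinates of such a path are paths in $E$. Let $\Psi_0$ consist of all their steps. Then
\[
w(\Psi_0)\le\sum_{j\ge j_0}2w_0(2j+2)4^{-j}|P|/\delta,
\]
which is at most $\eps/2$ for some $j_0\le C_0\log(|P|/\eps)$, where $C_0$ depends only on $w_0$ and $\delta$.

Each element of $N_{j_0}$ is $\langle\Psi_0\rangle$-parallel to an element of $N_j$ for every $j\ge j_0$. By the Borel--Cantelli lemma no pair lies in infinitely many $N_j$. As all types lie in $P$, it follows that $N_{j_0}\subseteq\langle\Psi_0\rangle^+$. Lemma~\ref{L-touch} gives a $\Psi\supseteq\Psi_0$ with $w(\Psi)\le\eps$ and $N_{j_0}\subseteq\langle\Psi\rangle$. Every element of $\cC$ is within distance $2j_0$ of $N_{j_0}$, so $d_\Psi\le4w_0j_0$ on $\cC$.
\end{proof}

\subsection{From approximate to exact connectivity}

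\begin{proposition}\label{P-giant}
Let $\cS$ be a subequivalence relation with $\Pb((pz,psz)\notin\cS)\le1/400$. Then there is a set $A$ with $\mu(A)\ge1/2$ and $\cR|_A\subseteq\cS^{++}$.
\end{proposition}

\begin{proof}
Put $\delta=1/400$. For a fixed $t\in\Gamma$, apply Lemma~\ref{L-core} with $E=\cS$ and a large $P$. Since $m\le1$, all components of $\cC$ are infinite, and so $\cC\subseteq\cS^+$. Thus
\[
\Pb((pz,ptz)\notin\cS^+)\le32\delta\qquad(t\in\Gamma).
\]

Next fix $g\in G$ and $\eta>0$. Choose a relatively compact $D_1\subseteq D$ of volume more than $1-\eta$ such that $gD_1$ meets only finitely many of the sets $D\lambda$. Let $t_n\to\infty$ in $\Gamma$. For each $n$, with probability at least $1-64\delta-\eta$ we have $t_nz\in D_1\times X$ and the pair $(pt_nz,pgt_nz)$ is $\cS^+$-parallel to $(pz,pgz)$. With at least the same probability this happens for infinitely many $n$. These pairs have finitely many types. Infinitely many of them are distinct, because for $z=(d,x)$ we have $pt_nz=\lambda_nx$ with $\lambda_n\in D_1^{-1}t_nd$, and so $\lambda_n\to\infty$. Hence $\Pb((pz,pgz)\notin\cS^{++})\le64\delta$. Writing $\cT=\cS^{++}$, we conclude that
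\[
\Pb((pz,p\ell z)\in\cT)\ge1-96\delta\qquad(\ell\in L).
\]

We finish with a standard convexity argument (compare \cite{IKT09}). Consider the Hilbert space of square-integrable fields that assign to $u\in Z$ a vector in $\ell^2(\Lambda pu/\cT)$. The group $L$ acts on it by translation. Let $\xi(u)$ be the point mass at the $\cT$-class of $pu$, and let $\xi'$ be the element of least norm in the closed convex hull of $L\xi$. Then $\xi'$ is nonnegative with pointwise $\ell^1$-norm at most one, and $\langle\xi',\xi\rangle\ge1-96\delta$. It is also $L$-invariant, so by Fubini's theorem $\xi'=\xi''\circ p$ for a field $\xi''$ on $X$ that is constant along orbits. Let $A$ be the set of $x$ such that $\xi''(x)$ gives mass more than $1/2$ to the class of $x$. Then $\mu(A)\ge1-192\delta>1/2$. At most one class in each orbit has mass more than $1/2$, so $\cR|_A\subseteq\cT$.
\end{proof}

\subsection{Sparse graphs}\label{SS-sparse}

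\begin{proposition}\label{P-approx}
For every weight $w$ and $\eps>0$ there are an orbit map $\rho$ and a graph $\Phi$ with $w(\Phi)<\eps$ and $\Pb((\rho pz,\rho psz)\notin\langle\Phi\rangle)\le1/400$.
\end{proposition}

\begin{proof}
Fix a small $\delta>0$. We write $O(\delta)$ for quantities bounded by an absolute constant times $\delta$. It suffices to make $w(\Phi)$ arbitrarily small with failure probability $O(\delta)$.

Choose a finite $Q\subseteq\Lambda$ and a $w_0\ge1$ such that the set $E_0$ of pairs with type in $Q$ and weight at most $w_0$ contains $(pz,psz)$ with probability at least $1-\delta$. Choose a relatively compact $D_0\subseteq D$ of volume at least $1-\delta$, and put $Z_0=D_0\times X$. If $u$ and $\ell u$ lie in $Z_0$, then the type of $(pu,p\ell u)$ lies in $D_0^{-1}\ell D_0$. Choose compact symmetric identity neighbourhoods $A\subseteq G$ and $B\subseteq\Gamma$ such that $A\times B$ contains $D_0$, $Q$, and the support of $\alpha$. Below, $C$ denotes constants that may depend on all these choices, but not on the scale parameters $k$ and $T$.

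We use three volume estimates. Since $\Lambda$ is discrete, for compact $S\subseteq L$ we have
\begin{equation}\label{E-count}
|\Lambda\cap S|\le C\vol((A\times B)S).
\end{equation}
The set $B^2$ is covered by finitely many left translates of $B$, and also by finitely many right translates. Moreover $1_{SB}*1_{BS'}\ge\vol(B)$ on $SS'$ for compact $S,S'\subseteq\Gamma$. Hence, if $S$ and $S'$ are compact sets of the form $B$ or $BS''B$, then
\begin{equation}\label{E-sub}
\vol(SS')\le C\vol(S)\vol(S').
\end{equation}
The same holds for $A$. Finally $\langle\alpha*1_{A^i},1_{A^{i+1}}\rangle=\vol(A^i)$, so the norm bound for $\alpha$ gives
\begin{equation}\label{E-grow}
\vol(A^{i+1})\ge2\vol(A^i).
\end{equation}

\medskip
\noindent\emph{Case 1: $\Gamma$ is nonamenable.} Lemma~\ref{L-tame} now applies to both factors, and we may assume that $B$ also satisfies \eqref{E-grow}. Let $k$ be large, $r=\lceil\sqrt k\rceil$, and $M=\vol(A^{2k})\vol(B)$. For $k<i\le2k$ let $n(i)\ge1$ be maximal with $\vol(A^i)\vol(B^{n(i)})\le M$. By \eqref{E-sub} and \eqref{E-grow}, this product is at least $M/C$ and $n(i)\le Ck$. With unions over $k<i\le2k$, put
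\begin{gather*}
F=\bigcup_iA^i\times B^{n(i)},\\
P_1=\Lambda\cap\bigcup_iA^{i+2}\times B^{n(i)+2},\qquad
P_2=\Lambda\cap\bigcup_iA^{i-r+2}\times B^{n(i)+2}.
\end{gather*}
The sets $P_1$ and $P_2$ are symmetric, and
\begin{equation}\label{E-diamond}
\vol(F)\ge kM/C,\qquad|P_2|\le Ck2^{-r}M,\qquad|P_1QP_1|\le CkM^2.
\end{equation}
For the first bound, sum the volumes of the disjoint sets $(A^i\setminus A^{i-1})\times B^{n(i)}$. The second follows from \eqref{E-count}--\eqref{E-grow}. For the third, $P_1QP_1$ is covered by the rectangles $A^{i+j+5}\times B^{n(i)+n(j)+5}$. Each of them contains at most $CM^2$ points of $\Lambda$, and those with a given value of $i+j$ are nested.

Let $f$ be uniformly distributed in $F$. Write it in a Borel way as $f=tga$, where $a\in A^r$ and $(g,t)\in A^{i-r}\times B^{n(i)}$ for some $i$. Consider the three jumps $z\mapsto az\mapsto gaz\mapsto fz$. In each of them the starting point has the law of $z$ and is independent of the group element applied. When both ends lie in $Z_0$, the type belongs to a fixed set with at most $C^r$ elements for the first jump and at most $C^k$ elements for the other two. Three applications of Lemma~\ref{L-tame} therefore give a graph $\Psi$ with $w(\Psi)\le3/k$ and a constant $C_1$ such that, with probability $1-O(\delta)$,
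\[
d_\Psi(pz,paz)\le C_1r,\quad d_\Psi(paz,pfz)\le C_1k,\quad pfz\in P_1pz\cap P_2paz.
\]

Let $R(x)$ be the set of $u\in P_1x$ for which some $y\in P_2u$ satisfies $d_\Psi(x,y)\le C_1r$ and $d_\Psi(y,u)\le C_1k$. By Markov's inequality, for $z$ outside a set of measure $O(\delta)$ at least half of the $f\in F$ satisfy $pfz\in R(pz)$. The fibres of $p$ have volume one, so $|R(x)|\ge\vol(F)/2$ outside a set of measure $O(\delta)$.

Take a $\pi$-sample $W$ with $\pi=2\log(1/\delta)/\vol(F)$. Put
\begin{gather*}
X_1=\{x:R(x)\cap W\ne\emptyset\},\\
E=\{(u,u')\in W^2:u'\ne u,\ u'\in P_1QP_1u\}.
\end{gather*}
The expectations of $\mu(W)$, $\bar\mu(E)$, and $\mu(X\setminus X_1)$ are at most $\pi$, $\pi^2|P_1QP_1|$, and $O(\delta)$. Fix a realization for which each is at most four times its bound. Let $\rho x\in R(x)\cap W$ for $x\in X_1$, and $\rho x=x$ otherwise.

By \eqref{E-diamond}, the pairs $(y,u)$ with $u\in W$, $y\in P_2u$, and $d_\Psi(y,u)\le C_1k$ form a set of measure at most $C2^{-r}$. Connecting them by Lemma~\ref{L-route} gives $\Psi'\supseteq\Psi$ with $w(\Psi')\le3/k+Ck2^{-r}$ and $d_{\Psi'}(x,\rho x)\le C_1r$ on $X_1$. Thus $d_{\Psi'}\le2C_1r+w_0$ on $\rho(E_0\cap X_1^2)$. Off the diagonal this set is contained in $E$, and $\bar\mu(E)\le C/k$ by \eqref{E-diamond}. Lemma~\ref{L-route} now gives $\Phi$ with $\rho(E_0\cap X_1^2)\subseteq\langle\Phi\rangle$ and
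\[
w(\Phi)\le3/k+Ck2^{-r}+Cr/k.
\]
This tends to zero as $k\to\infty$, and $(pz,psz)\in E_0\cap X_1^2$ with probability $1-O(\delta)$.

\medskip
\noindent\emph{Case 2: $\Gamma$ is amenable.} Let $T=BT_0B$, where $T_0\ni e$ is compact and symmetric. Since $\Gamma$ is noncompact, $N=\vol(T)$ can be made arbitrarily large. Put $P=\Lambda\cap(A^2\times T^3)$. By \eqref{E-count} and \eqref{E-sub} we have $|P^3|\le N^C$. Let $t$ be uniformly distributed in $T$. Lemma~\ref{L-tame} gives a graph $\Psi$ with $w(\Psi)\le1/N$ and a number $1\le r\le C\log N$ such that, with probability $1-O(\delta)$, the point $ptz$ belongs to $R(pz)$, where
\[
R(x)=\{y\in Px:d_\Psi(x,y)\le r\}.
\]

For $u\in Z$ and $y\in X$, the set $\{t'\in\Gamma:t'u\in D_0\times\{y\}\}$ lies in a right translate of $B$. Therefore
\begin{equation}\label{E-spread}
|p(Su)|\ge\vol(S)/\vol(B)\quad\text{whenever }S\subseteq\Gamma\text{ and }Su\subseteq Z_0.
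\end{equation}
As in Case 1, it follows that $|R(x)|\ge N_1:=N/(2\vol(B))$ outside a set of measure $O(\delta)$. Sampling with $\pi=\log(1/\delta)/N_1$ gives a set $W$ with $\mu(W)\le C/N$, a set $X_1$ of measure $1-O(\delta)$, and an orbit map $\rho$ with $\rho x\in R(x)\cap W$ on $X_1$. Put
\[
E=\{(u,u')\in W^2:u'\in P^3u,\ d_\Psi(u,u')\le3r\}.
\]

We claim that there is an $E'\subseteq E$ with $\langle E'\rangle=\langle E\rangle$ and $\bar\mu(E')\le C(\log N)/N$. By amenability there is a compact $\Omega\subseteq\Gamma$ with $0<\vol(T^{11}\Omega)\le2\vol(\Omega)$ \cite{EG67}. By Fubini's theorem there is a $d\in D$ such that $t'd\in D_0\Lambda$ for at least half of the $t'\in\Omega$. The set $F=\Lambda\cap D_0^{-1}\Omega d$ has at least $\vol(\Omega)/(2\vol(B))$ elements by \eqref{E-spread}. Since $P^3F\subseteq(A^7\times T^{10}\Omega)d$, the estimate \eqref{E-count} gives $|P^3F|\le C|F|$.

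Let $U$ be a $\pi'$-sample with $\pi'=\min\{1,(\log|P^3|)/|F|\}$. Let $E'$ consist of a spanning forest of the restriction of $E$ to $W\cap P^3Fu$ for each $u\in U$, together with all $(x,y)\in E$ such that $x\notin FU$. Then $\langle E'\rangle=\langle E\rangle$, and the expectation of $\bar\mu(E')$ is at most
\[
\big(\pi'|P^3F|+|P^3|(1-\pi')^{|F|}\big)\mu(W)\le C(\log N)/N.
\]
This proves the claim.

By Lemma~\ref{L-route} there is a $\Psi'\supseteq\Psi$ with $E\subseteq\langle\Psi'\rangle$ and $w(\Psi')\le C(\log N)^2/N$. The relation $\cS=\{(x,y)\in\cR:(\rho x,\rho y)\in\langle\Psi'\rangle\}$ contains $(pz,ptz)$ with probability $1-O(\delta)$. Put $E_1=E_0\cap X_1^2$. With probability $1-O(\delta)$ we have $tz\in Z_0$, and $(pz,psz)$ and $(ptz,ptsz)$ are $\cS$-parallel elements of $E_1$. Let $E_2$ be the set of elements of $E_1$ that are $\cS$-parallel to at least $N_1$ elements of $E_1$. By Markov's inequality and \eqref{E-spread}, $(pz,psz)\in E_2$ with probability $1-O(\delta)$.

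Lemma~\ref{L-touch}(i) gives $E_3\subseteq E_2$ with $\bar\mu(E_3)\le C/N$ and $E_2\subseteq\langle\cS\cup E_3\rangle$. On $\rho E_3$ we have $d_{\Psi'}\le2r+w_0$. A last application of Lemma~\ref{L-route} gives $\Phi$ with $\rho E_2\subseteq\langle\Phi\rangle$ and $w(\Phi)\le C(\log N)^2/N$, which tends to zero as $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-WSC}]
By Proposition~\ref{P-normal} we may assume that $\Lambda$ is itself a lattice as above. Given $w$ and $\eps$, Proposition~\ref{P-approx} provides a relation $\cS$ with $\cost_w(\cS)<\eps$ to which Proposition~\ref{P-giant} applies. Since $\cost_w(\cS^{++})=\cost_w(\cS)$, there are $\rho$ and $\Phi$ with $w(\Phi)<\eps$ and $\rho(\cR|_A)\subseteq\langle\Phi\rangle$, where $\mu(A)\ge1/2$. So $W=\rho(A)$ satisfies $\cR|_W\subseteq\langle\Phi\rangle$ and $\mu(\Lambda W)\ge1/2$. Restrict $\Phi$ to $\Lambda W$, repeat the argument on the complement with $\eps/2$, and so on. The unions of the resulting sets and graphs witness property WSC with bound $2\eps$.
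\end{proof}

\section{Entropy and orbit equivalence}\label{S-entropy}

\begin{theorem}\label{T-entropy}
Let $\Lambda\act(X,\mu)$ and $H\act(Y,\nu)$ be orbit equivalent free p.m.p.\ actions with property WSC. Then they have the same maximum sofic entropy and, if they are ergodic, the same Rokhlin entropy.
\end{theorem}

We begin by recording a cocycle on a complete section. This will be used again in Section~\ref{S-Pinsker}.

\begin{lemma}\label{L-code}
Suppose that $\Lambda\act X$ has property WSC. Let $c:\Lambda\times X\to H$ be a cocycle into a countable group and let $\eps>0$. Then there are $(\lambda_j,h_j)\in\Lambda\times H$ and $E_j\subseteq X$ for $j\ge1$ such that
\begin{enumerate}
\item $c(\lambda_j,x)=h_j$ for $x\in E_j$, and $\sum_jj\mu(E_j)<\eps$,
\item $W=\bigcup_jE_j$ is a complete section containing each $\lambda_jE_j$,
\item for each $(x,y)\in\cR|_W$, some composition of the maps $\theta_j=\lambda_j|_{E_j}$ sends $x$ to $y$.
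\end{enumerate}
\end{lemma}

\begin{proof}
Enumerate $\Lambda\times H$ as $(\lambda_j,h_j)$ and label $(x,\lambda x)$ by the index of $(\lambda,c(\lambda,x))$. Let $w(x,y)$ be the larger of the labels of $(x,y)$ and $(y,x)$. Take a complete section $W_0$ and a graph $\Phi$ with $w(\Phi)<\eps/2$ and $\cR|_{W_0}\subseteq\langle\Phi\rangle$. Symmetrize $\Phi$ and delete the components that miss $W_0$. Let $E_j$ be the set of first coordinates of the edges labelled $j$. As $W_0$ meets every orbit in an infinite set, each of its points is a vertex of $\Phi$, and the assertions follow.
\end{proof}

A nonempty word $\omega$ in the $\theta_j$ has a domain $D_\omega$, which is a finite intersection of $\Lambda$-translates of the $E_j$. Multiplying out the $\lambda_j$ and the $h_j$ gives elements $\lambda_\omega$ and $h_\omega$, and
\begin{equation}\label{E-words}
\{x\in W\cap\lambda^{-1}W:c(\lambda,x)=h\}=\bigcup\{D_\omega:\lambda_\omega=\lambda,\ h_\omega=h\}.
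\end{equation}

To prove Theorem~\ref{T-entropy}, assume that the two actions are on the same space and have the same orbits. Define $c$ and $\kappa$ by $\lambda x=c(\lambda,x)x$ and $hx=\kappa(h,x)x$. Apply Lemma~\ref{L-code} to $c$ and put $E_0=W$. Enumerate $H$ starting with $e$, and let $b(x)$ be the first $h$ with $x\in hW$.

Let $(\sigma,\varphi_0)$ and $(\sigma,\varphi)$ be models for $\Lambda$ on the same set $V$. Put $\tau'_hv=\sigma_{\kappa(h,\varphi_0v)}v$. Let $\tau_e$ be the identity, and for $h\ne e$ let $\tau_h$ be a permutation agreeing with $\tau'_h$ at as many points as possible. The map $\tau$ depends only on $(\sigma,\varphi_0)$. Define
\[
\psi(v)=h\varphi(\tau_h^{-1}v),\qquad\text{where }h=b(\varphi_0v).
\]
Note that $\psi=\varphi$ on $V_W:=\varphi_0^{-1}W$.

\begin{lemma}\label{L-transfer}
For every test $\ft'$ for the $H$-action there are a test $\ft$ for the $\Lambda$-action and a $J$ with the following property. If $(\sigma,\varphi_0)$ and $(\sigma,\varphi)$ pass $\ft$ and $\varphi^{-1}E_j=\varphi_0^{-1}E_j$ for $0\le j\le J$, then $(\tau,\psi)$ passes $\ft'$.
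\end{lemma}

\begin{proof}
Otherwise there is a net of counterexamples indexed by $(\ft,J)$. Say that an assertion holds for \emph{most} $v$ if the measure of the exceptional set tends to zero along the net. A net of models $(\sigma,\varphi)$ eventually passes every test exactly when, for all group elements and all Borel sets $A$,
\begin{itemize}
\item[(M1)] the multiplicativity and freeness conditions hold for most $v$,
\item[(M2)] $\m(\varphi^{-1}A)\to\mu(A)$,
\item[(M3)] $1_A(\varphi\sigma_\lambda v)=1_A(\lambda\varphi v)$ for most $v$.
\end{itemize}
We verify these for $(\tau,\psi)$. By (M2), a countably-valued function of $\varphi v$ or $\varphi_0v$ lies in a fixed finite set outside an arbitrarily small proportion of $V$. We may therefore substitute such functions for the fixed group elements in (M1) and (M3), and replace $1_A$ by any countably-valued function.

Accordingly, for each countably-valued $f$ and $h\in H$ we have $f(\varphi_0\tau'_hv)=f(h\varphi_0v)$ for most $v$. The cocycle identity then gives $\tau'_k\tau'_hv=\tau'_{kh}v$ for most $v$. Since $\tau'_ev=v$ for most $v$, the map $\tau'_h$ is injective off a negligible set, and so $\tau_hv=\tau'_hv$ for most $v$. Also $\kappa(h,x)\ne\kappa(k,x)$ for $h\ne k$. Thus $(\tau,\varphi_0)$ satisfies (M1)--(M3).

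For each word $\omega$, (M3) and the agreement on the sets $E_j$ show that $1_{D_\omega}(\varphi v)=1_{D_\omega}(\varphi_0v)$ for most $v$. By \eqref{E-words}, the set $W\cap h^{-1}W$ is the union of the $D_\omega$ with $h_\omega=h$, and on $D_\omega$ we have $\kappa(h,\cdot)=\lambda_\omega$. Finitely many of these sets exhaust the union up to arbitrarily small measure. Using (M2) for both models, we obtain for each $h$ and most $v\in V_W$ that
\begin{equation}\label{E-agree}
\tau_hv\in V_W\iff h\varphi_0v\in W\iff h\varphi v\in W,
\end{equation}
and that $\kappa(h,\varphi v)=\kappa(h,\varphi_0v)$ when these conditions hold. Consequently, for each Borel set $A$,
\begin{equation}\label{E-equiv}
1_A(\varphi\tau_hv)=1_A(h\varphi v)\quad\text{for most }v\in V_W\cap\tau_h^{-1}V_W.
\end{equation}

Put $W_h=\{x:b(hx)=h\}$. This is $W$ with finitely many $H$-translates of $W$ removed, and $X=\bigsqcup_hhW_h$. By \eqref{E-agree}, for most $u$ we have $b(\varphi_0\tau_hu)=h$ if and only if $\varphi u\in W_h$. Hence
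\[
\m\{v:b(\varphi_0v)=h,\ \psi v\in A\}\to\mu(W_h\cap h^{-1}A),
\]
and summing over $h$ gives (M2) for $\psi$.

Finally fix $k\in H$. For $v\in V$ put $h=b(\varphi_0v)$, $h'=b(\varphi_0\tau_kv)$, $u=\tau_h^{-1}v$, and $u'=\tau_{h'}^{-1}\tau_kv$. For most $v$, both $u$ and $u'$ lie in $V_W$ and $u'=\tau_{h'^{-1}kh}u$. By \eqref{E-equiv}, for most $v$ we have
\[
1_A(\psi\tau_kv)=1_A(h'\varphi u')=1_A(kh\varphi u)=1_A(k\psi v).
\]
This is (M3). So $(\tau,\psi)$ eventually passes $\ft'$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-entropy}]
By symmetry it suffices to prove one inequality for each entropy.

\emph{Sofic entropy.} Let $\eps>0$ and let $a<h_\mu(\Lambda\act X)$ be real. There is a finite partition $\sP$ such that every test $\ft$ admits a $\sigma$ with $N(\sP,\ft,\sigma)\ge e^{a|V|}$. By \eqref{E-ent} we can choose the sets $E_j$, together with numbers $\mu(E_j)<p_j\le1/2$, so that $\sum_{j\ge0}\ent(p_j)<\eps$. Choose $0<\eta<1/4$ with $\ent(2\eta)+2\eta\log|\sP|<\eps$ and a finite $F\subseteq\Lambda$ with $\mu(FW)>1-\eta$. Put $\sQ=\bigvee_{\lambda\in F}\lambda^{-1}\sP$.

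Let $\ft'$ be a test for $H$, and take $\ft$ and $J$ from Lemma~\ref{L-transfer}. By refining $\ft$ we can ensure two more things for models that pass it.
\begin{enumerate}
\item $\m(\varphi^{-1}E_j)\le p_j$ for $j\le J$.
\item Two models with the same $\sigma$, the same set $\varphi^{-1}W$, and the same $\sQ$-name on this set have $\sP$-names that differ on at most $2\eta|V|$ points.
\end{enumerate}
For (ii), note that for $\lambda\in F$ and most $u$, the $\sP$-atom of $\varphi\sigma_\lambda u$ is that of $\lambda\varphi u$. It is therefore determined by the $\sQ$-atom of $\varphi u$. Moreover, by (M2) and (M3) the sets $\sigma_\lambda\varphi^{-1}W$ for $\lambda\in F$ cover a proportion of $V$ tending to $\mu(FW)$.

Take $\sigma$ and at least $e^{a|V|}$ models $(\sigma,\varphi)$ that pass $\ft$ and have distinct $\sP$-names. By (i) there are at most $e^{\eps|V|}$ possibilities for $(\varphi^{-1}E_j)_{j\le J}$, so at least $e^{(a-\eps)|V|}$ of the models share one. Fix $\varphi_0$ among these, and hence fix $\tau$. By (ii), these models have at least $e^{(a-2\eps)|V|}$ distinct $\sQ$-names on $V_W$. Since $\psi=\varphi$ on $V_W$, Lemma~\ref{L-transfer} gives
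\begin{equation}\label{E-many}
N(\sQ,\ft',\tau)\ge e^{(a-2\eps)|V|}.
\end{equation}

It remains to find one sequence that works for all $\ft'$. Fix a countable $H$-invariant algebra $\sA\supseteq\sQ$ which is dense in measure. Applying \eqref{E-many} to a cofinal sequence of tests with partitions in $\sA$ produces a sofic approximation sequence $\Sigma'$ for $H$. Let $(\sC,F',\delta)$ be an arbitrary test with $\sC$ refining $\sQ$. Approximate the nonempty atoms $B_i$ of $\sC_{F'}$ closely by a partition $\{B_i'\}\subseteq\sA$, with $B_i'$ in the same $\sQ$-atom as $B_i$. Let $T:X\to X$ send each $B_i'$ to a point of $B_i$. Then $T^{-1}A$ belongs to $\sA$ and is close to $A$ for every union $A$ of the $B_i$. So if $(\tau,\psi)$ passes a fine enough test from $\sA$, then $(\tau,T\psi)$ passes the given test and has the same $\sQ$-name. Hence $h_{\Sigma',\mu}(H\act X)\ge a-2\eps$, as required.

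\emph{Rokhlin entropy.} Let $\xi$ be a countable generating partition for $\Lambda$. Let $\zeta$ be the partition generated by the $E_j$, whose entropy is as small as we wish by \eqref{E-ent}. By \eqref{E-words}, the algebras $\sF=\sB_\Lambda(\zeta)$ and $\sF'=\sB_H(\zeta)$ have the same trace on $W$, namely the $\sigma$-algebra generated by the $D_\omega$.

Write $X=\bigsqcup_\lambda\lambda U_\lambda$ with $U_\lambda\subseteq W$ and $U_\lambda\in\sF$. Almost every point lies in only finitely many $U_\lambda$. Let $\xi'$ be constant off $W$, and at $x\in W$ let it record those $\lambda$ with $x\in U_\lambda$ together with the $\xi$-atoms of the points $\lambda x$. Writing $I$ for conditional information, we have
\[
\Ent(\xi'\mid\sF')=\Ent(\xi'\mid\sF)\le\sum_\lambda\int_{U_\lambda}I(\lambda^{-1}\xi\mid\sF)\,d\mu=\Ent(\xi\mid\sF)\le\Ent(\xi).
\]
For $x\in W$ and $\lambda\in\Lambda$ we have $\lambda x=\lambda'h_\omega x$ for some $\lambda'$ and $\omega$ with $\lambda=\lambda'\lambda_\omega$, $x\in D_\omega$, and $h_\omega x\in U_{\lambda'}$. These conditions on $x$ are $\sF'$-measurable. So $\sB_H(\xi'\vee\zeta)$ contains $W\cap\lambda^{-1}A$ for all $\lambda\in\Lambda$ and $A\in\xi$. It therefore contains all Borel subsets of $W$, and hence of $X$. By subadditivity the Rokhlin entropy of $H\act X$ is at most $\Ent(\zeta)+\Ent(\xi)$.
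\end{proof}

Theorem~\ref{T-A} follows from Theorems~\ref{T-WSC} and~\ref{T-entropy}.

\begin{proof}[Proof of Theorem~\ref{T-D}]
Identify the two spaces. There is a continuous cocycle $c:\Lambda\times X\to H$ with $\lambda x=c(\lambda,x)x$ such that each $c(\cdot,x)$ is a bijection \cite[Section~2.2]{KL23}. The actions have the same invariant probability measures. For any such measure $\mu$, the map $(x,\omega)\mapsto(x,\omega\circ c(\cdot,x)^{-1})$ is an orbit equivalence between the free actions on $X\times\{0,1\}^\Lambda$ and $X\times\{0,1\}^H$, where the second factors carry the uniform Bernoulli measures and the right shifts. Taking the product with this Bernoulli action adds $\log2$ to the maximum sofic entropy (\cite[Section~8]{Bow10} and \cite[Corollary~B$'$]{Aus16b}). So $h_\mu(\Lambda\act X)=h_\mu(H\act X)$ by Theorem~\ref{T-A}. By the variational principle \cite[Theorem~10.35]{KL16}, the topological entropy is the supremum of the measure entropies, and the result follows.
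\end{proof}

\section{Cocycles and the Pinsker algebra}\label{S-Pinsker}

In this section $\Lambda$ is nonamenable and Hilbert spaces are real. We prove the following, which together with Theorem~\ref{T-WSC} gives Theorem~\ref{T-B}.

\begin{theorem}\label{T-descent}
The conclusion of Theorem~\ref{T-B} holds for every free ergodic p.m.p.\ action with property WSC of a nonamenable group.
\end{theorem}

For an invariant $\sigma$-algebra $\sG$, write $X\times_\sG X$ for the relatively independent self-joining over $\sG$, with coordinates $(x,x')$.

\begin{lemma}\label{L-gap}
There are a finite set $S\subseteq\Lambda$ and a constant $C$ such that, whenever $\sG=\Pi(\sG)$ and $k\in L^2(X\times_\sG X)$,
\[
\|k-\Eb[k\mid x']\|_2\le C\max_{\lambda\in S}\|k\circ(\lambda\times\lambda)-k\|_2.
\]
\end{lemma}

\begin{proof}
The algebraic crossed product $\mathfrak A=L^\infty(\sG)\rtimes\Lambda$ acts on $\cK=L^2(X)\ominus L^2(\sG)$. It also acts on $\cL=L^2(\sG)\otimes\ell^2(\Lambda)$, with $\Lambda$ acting diagonally. We claim that $\cK$ embeds in a multiple of $\cL$.

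Granting this, the embedding commutes with $L^\infty(\sG)$ and so is given by an equivariant field of isometries over the factor $\sG$. Pulling this field back along $x'$ embeds the orthogonal complement in $L^2(X\times_\sG X)$ of the functions of $x'$ into a multiple of $L^2(X)\otimes\ell^2(\Lambda)$. By Fell's absorption principle the latter is a multiple of the regular representation of $\Lambda$. The lemma then follows from nonamenability.

To prove the claim, take a maximal orthogonal family of subrepresentations of $\cK$ that embed in $\cL$, and let $f\in\cK$ be orthogonal to all of them. The representation generated by $f$ is disjoint from $\cL$. We must show that $f=0$.

Fix $N\ge1$. On $X\times[0,1]^\Lambda$ put $q(x,\theta)=N\lfloor f(x)/N+\theta_e\rfloor$ and $r=q-f$. Given $x$, the translates of $r$ are independent with mean zero. Hence the map $r\mapsto\Eb[r^2\mid\sG]^{1/2}\otimes\delta_e$ embeds the representation generated by $r$ into $\cL$. By disjointness, the projection onto the closure of $\mathfrak A(f\oplus r)$ is block diagonal, so it fixes $f\oplus0$. Thus there is an $a\in\mathfrak A$ with $\|aq-f\|_2<1/N$.

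Now replace the independent labels by a colouring $\chi$ as in Section~\ref{SS-orbit}, for a finite set containing the inverses of the group elements that occur in $a$. Let $u_i$ be independent and uniform in $[0,1]$, and put $q_u(x)=N\lfloor f(x)/N+u_{\chi(x)}\rfloor$. Averaging over $u$ gives
\[
\Eb\|aq_u-f\|_2^2<N^{-2},\qquad\Eb\|q_u/N\|_1=\|f\|_1/N.
\]
Choose $u$ so that both quantities are at most three times these bounds. The function $q_u/N$ is integer-valued, so by \eqref{E-ent} the entropy of the partition $\xi_N$ into its level sets tends to zero as $N\to\infty$. Moreover $f$ is within $2/N$ of a $\sG\vee\sB_\Lambda(\xi_N)$-measurable function. Joining the $\xi_N$ along rapidly increasing sequences shows that $f$ is $\Pi(\sG)$-measurable. So $f\in L^2(\sG)\cap\cK=\{0\}$.
\end{proof}

Fix an action as in Theorem~\ref{T-descent} and a cocycle $c:\Lambda\times X\to H$.

\begin{lemma}\label{L-filtration}
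There are invariant $\sigma$-algebras $\sG_1\supseteq\sG_2\supseteq\cdots$ with $\Pi(\sG_n)=\sG_n$ and $\bigcap_n\sG_n=\Pi$, and maps $b_n:X\to H$, such that the cocycle
\[
c_n(\lambda,x)=b_n(\lambda x)^{-1}c(\lambda,x)b_n(x)
\]
is $\sG_n$-measurable. Moreover $b_n^{-1}b_m$ is $\sG_n$-measurable for $m>n$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{L-code} so that the sets $E_j$ generate a partition $\zeta_n$ with $\Ent(\zeta_n)<2^{-n}$. Choose a $\sB_\Lambda(\zeta_n)$-measurable map $\gamma:X\to\Lambda$ with $\gamma(x)x\in W$, and put $b_n(x)=c(\gamma(x),x)^{-1}$. Then
\[
c_n(\lambda,x)=c\big(\gamma(\lambda x)\lambda\gamma(x)^{-1},\gamma(x)x\big),
\]
which is $\sB_\Lambda(\zeta_n)$-measurable by \eqref{E-words}. Put $\sG_n=\Pi(\sB_\Lambda(\bigvee_{m\ge n}\zeta_m))$. Each $\sG_n$ contains $\Pi$ and lies in a factor generated by a partition of entropy less than $2^{2-n}$. So the intersection is $\Pi$.

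The last assertion is the usual weak mixing argument \cite{Pop07,Fur07}. The function $u=b_n^{-1}b_m$ satisfies $u(\lambda x)=c_n(\lambda,x)u(x)c_m(\lambda,x)^{-1}$. Hence the set $\{u(x)=u(x')\}$ is invariant in $X\times_{\sG_n}X$, and by Lemma~\ref{L-gap} its indicator depends only on $x'$. Since $u$ is countably-valued, this set has positive conditional probability given $x'$. It is therefore conull, which means that $u$ is $\sG_n$-measurable.
\end{proof}

Let $p_n(x)\in\ell^1(H)$ be the conditional law of $b_n$ given $\sG_n$. The key point is that these laws do not spread out.

\begin{lemma}\label{L-tight}
$\inf_n\int\|p_n(x)\|_2^2\,d\mu(x)>0$.
\end{lemma}

\begin{proof}
Put $\sA_n=\sG_n\vee\sB(b_n)$. For $m>n$, Lemma~\ref{L-filtration} gives $\sA_n=\sG_n\vee\sB(b_m)$. In particular the algebras $\sA_n$ decrease.

Fix $m>n$. For a countably-valued function $\beta$ on $X$, define a function on $X\times_{\sG_m}X$ by
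\[
k_\beta(x,x')=\frac{\mu(\beta=i\mid\sG_n)(x')}{\mu(\beta=i\mid\sG_m)(x')},\qquad\text{where }i=\beta(x).
\]
Then $\Eb[k_\beta\mid x']=1$. If $\gamma$ is another countably-valued function, then integrating first in $x$ gives
\begin{equation}\label{E-k}
\|k_{(\beta,\gamma)}-k_\beta\|_1=\sum_j\big\|\mu(\gamma=j\mid\sG_n\vee\sB(\beta))-\mu(\gamma=j\mid\sG_m\vee\sB(\beta))\big\|_1.
\end{equation}

Fix $\lambda\in\Lambda$ and take $\gamma=c(\lambda,\cdot)$. For $\beta=b_m$ the two $\sigma$-algebras in \eqref{E-k} are $\sA_n$ and $\sA_m$. For $\beta=b_m\circ\lambda$ they are $\lambda^{-1}\sA_n$ and $\lambda^{-1}\sA_m$. In both cases \eqref{E-k} tends to zero as $n\to\infty$, uniformly in $m>n$, by reverse martingale convergence. Since $b_m\circ\lambda=\gamma b_mc_m(\lambda,\cdot)^{-1}$, the variables $(b_m,\gamma)$ and $(b_m\circ\lambda,\gamma)$ differ by a $\sG_m$-measurable relabelling. So $k_{(b_m,\gamma)}=k_{(b_m\circ\lambda,\gamma)}$. Finally $k_{b_m\circ\lambda}=k_{b_m}\circ(\lambda\times\lambda)$. Writing $k=k_{b_m}$, we conclude that
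\[
\|\sqrt k\circ(\lambda\times\lambda)-\sqrt k\|_2^2\le\|k\circ(\lambda\times\lambda)-k\|_1\to0
\]
as $n\to\infty$, uniformly in $m>n$.

By Lemma~\ref{L-gap}, $\sqrt k$ is then close in $L^2$ to the nonnegative function $g=\Eb[\sqrt k\mid x']$. Given $x'$, the function $\sqrt k$ has $L^2$-norm one, so $\|g-1\|_2\le\|g-\sqrt k\|_2$. Hence we can fix $n$ such that $\|k-1\|_1\le1/2$ for all $m>n$.

The quantity $\|k-1\|_1$ is the expected $\ell^1$-distance between $p_m$ and the conditional law of $b_m$ given $\sG_n$. The latter law is the right translate of $p_n$ by $b_n^{-1}b_m$. Choose a finite $F\subseteq H$ with $\mu(b_n\in F)\ge3/4$. Then for all $m>n$,
\[
\tfrac14\le\int p_m(x)\big(Fb_n(x)^{-1}b_m(x)\big)\,d\mu(x)\le|F|^{1/2}\int\|p_m(x)\|_2\,d\mu(x).
\]
The finitely many remaining integrals in the statement are positive, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-descent}]
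Let $\cH_n$ be the space of $f\in L^2(X\times H)$ such that $x\mapsto f(x,b_n(x)h)$ is $\sG_n$-measurable for every $h$. By Lemma~\ref{L-filtration} these closed subspaces decrease, and they are invariant under the maps $f\mapsto f_{\lambda,k}$, where
\[
f_{\lambda,k}(x,h)=f(\lambda x,c(\lambda,x)hk)\qquad(\lambda\in\Lambda,\ k\in H).
\]
The projection of $1_{X\times\{e\}}$ onto $\cH_n$ has squared norm $\int\|p_n\|_2^2\,d\mu$. By Lemma~\ref{L-tight} there is therefore a nonzero $f\in\bigcap_n\cH_n$.

Put $I=\Lambda\times H$ and $F(x)=(f_i(x,\cdot))_{i\in I}\in\ell^2(H)^I$. By ergodicity $F(x)\ne0$ almost everywhere. The group $H$ acts on $\ell^2(H)^I\setminus\{0\}$ by left translation. To each element assign the finite subset of $H$ on which its first nonzero coordinate has maximal modulus. This assignment is equivariant, so stabilizers are finite and there is a Borel choice of one point in each orbit. Let $F_0(x)$ be the chosen point in the orbit of $F(x)$. Since $b_n(x)^{-1}F(x)$ is $\sG_n$-measurable, so is $F_0$. This holds for all $n$, so $F_0$ is $\Pi$-measurable. Write $F(x)=b(x)F_0(x)$, let $K_x$ be the stabilizer of $F_0(x)$, and put $c'(\lambda,x)=b(\lambda x)^{-1}c(\lambda,x)b(x)$.

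Regard $F_0(x)$ as the function $h\mapsto(f_i(x,b(x)h))_i$ from $H$ to $\mathbb R^I$. The family $(f_i)$ is closed under right translations. So if this function takes the same value at $h$ and $h'$, then it takes the same value at $hk$ and $h'k$ for all $k$. Its level sets are thus exactly the cosets $K_xh$. The cocycle identity gives
\[
F_0(\lambda x)(c'(\lambda,x)h)=\pi_\lambda\big(F_0(x)(h)\big),
\]
where $\pi_\lambda$ is a permutation of the coordinates depending only on $\lambda$. It follows that
\[
c'(\lambda,x)K_x=K_{\lambda x}c'(\lambda,x)=\{h:F_0(\lambda x)(h)=\pi_\lambda(F_0(x)(e))\},
\]
and the right side is $\Pi$-measurable. By ergodicity, the groups $K_x$ are almost all conjugate to one finite group $K$. After multiplying $b$ on the right by a $\Pi$-measurable function we have $K_x=K$. Then $c'$ takes values in $N_H(K)$ and $c'K$ is $\Pi$-measurable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-C}]
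Assume that the actions are on the same space, with $\lambda x=c(\lambda,x)x$. Take $K$ and the transfer function $b$ from Theorem~\ref{T-B}, and put $N=N_H(K)$. The map $x\mapsto b(x)N$ from $X$ to $H/N$ is $H$-equivariant, so $H/N$ carries an invariant probability measure and is finite. Thus $K$ has finitely many conjugates. By Dietzmann's lemma they generate a finite normal subgroup of $H$. So $K$ is trivial, which proves the first assertion.

If $\Pi$ is trivial, then $b(\lambda x)^{-1}c(\lambda,x)b(x)=\rho(\lambda)$ for a homomorphism $\rho:\Lambda\to H$. The map $\Theta(x)=b(x)^{-1}x$ satisfies $\Theta(\lambda x)=\rho(\lambda)\Theta(x)$. It is injective on a nonnull level set of $b$, so the translates of this set by $\ker\rho$ are disjoint. Hence $\ker\rho$ is finite, and therefore trivial. By freeness $\Theta$ is then injective. As an injective orbit map it preserves the measure, so it maps almost every orbit onto itself. It follows that $\rho$ is surjective, and $\Theta$ is the required conjugacy.
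\end{proof}

\end{document}
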